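\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\z}{\zeta}
\newcommand{\e}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Absolutely continuous spectrum over arbitrary dynamics]
{CMV and Schr\"odinger operators with absolutely continuous spectrum over arbitrary dynamics. Bernoulli coefficients, mobility edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the presence of absolutely continuous spectrum puts no restriction on the ergodic type of the coefficients of a one-dimensional operator. Let $E$ be a closed proper subset of the unit circle (CMV matrices) or a compact subset of $(0,2)$ (discrete Schr\"odinger operators). We construct a shift-equivariant, almost local nonlinear filter that turns every small bounded sequence into coefficients whose transfer matrices are bounded on $E$. It has three consequences.
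1) Every aperiodic measure preserving system is isomorphic to a coefficient process with purely absolutely continuous spectrum on $E$.
2) There are Bernoulli coefficients with stretched exponential decay of correlations and with prescribed, sharp mobility edges.
3) Every homeomorphism with a nonperiodic orbit carries nonconstant continuous sampling functions with absolutely continuous spectrum. Over the skew-shift they can be $C^\infty$. Over the full shift they can be almost H\"older, while H\"older potentials are known to be impossible.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{How much order does absolutely continuous spectrum impose?}
Absolutely continuous (a.c.) spectrum in one dimension has long been read as a sign of almost periodicity. Peherstorfer, Volberg and Yuditskii \cite{PVY} start from this principle. They confirm it for CMV matrices with a Szeg\H o density on an arc and a Blaschke sequence of eigenvalues outside the arc. For Jacobi matrices on homogeneous sets see \cite{SY,PY}.

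When nothing is assumed about the rest of the spectrum, the basic result is the following. It is due to Kotani \cite{K,S83} and Remling \cite{R}; for CMV matrices see \cite[Sect.~10.11]{S} and \cite{BRZ}.

\begin{theorem}\label{kotani}
Let the coefficients form a stationary ergodic process, bounded in the Schr\"odinger case and bounded away from the unit circle in the CMV case. Let $\gamma$ be the Lyapunov exponent and $Z=\{\gamma=0\}$. Almost surely $Z$ is an essential support of the a.c.\ spectrum. Every sequence in the topological support of the process is reflectionless on $Z$.
\end{theorem}

For summable coefficients, being reflectionless on $Z$ means that $Z$ lies, up to a null set, in the free spectrum and that the reflection coefficient vanishes a.e.\ on $Z$. In general it forces the past of the sequence to determine its future, provided $|Z|>0$.

The Kotani--Last conjecture asserted that the process is then almost periodic. It was disproved by Avila \cite{A}, whose continuum examples can be weakly mixing, and by Volberg and Yuditskii \cite{VY}; see also \cite{DY,YZ}, and \cite{DLS} for recent work on Widom sets. These examples are all derived from periodic systems or from group rotations. To our knowledge, no example with a.c.\ spectrum was known to be mixing or to have positive entropy.

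For chaotic dynamics the known results point the other way.

\begin{theorem}[Avila--Damanik--Zhang \cite{ADZ}]\label{adz}
Take a subshift of finite type with a fixed point, and a fully supported ergodic measure with local product structure. For every nonconstant H\"older sampling function, the Lyapunov exponent of the Schr\"odinger operator vanishes on at most a discrete set.
\end{theorem}

It is thus natural to ask which dynamical systems are compatible with a.c.\ spectrum. We prove that all of them are.

\subsection{Operators with small coefficients}
Put $\bbT=\bbR/2\pi\bbZ$ and $\z=e^{i\xi}$. Let $dm$ be normalized Lebesgue measure and $\hat f(p)=\int f\z^{-p}dm$. We treat two classes of operators in $l^2(\bbZ)$ together. Each is given by a sequence $v=(v_n)$.
\begin{itemize}
\item[(C)] The CMV matrix with Verblunsky coefficients $\bar v_n$. The spectral parameter is $\z$, and $E$ is a closed proper subset of the unit circle.
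\item[(S)] The operator $\psi_n\mapsto\psi_{n+1}+\psi_{n-1}+v_n\psi_n$ with real $v_n$. The spectral parameter is $x$, written as $2\cos(\xi/2)$, $0<\xi<2\pi$, when $|x|<2$. The set $E$ is a compact subset of $(0,2)$.
\end{itemize}
We assume $|E|>0$. The one-step transfer matrices are, respectively,
\begin{equation}\label{tm}
A_n=\frac1{\sqrt{1-|v_n|^2}}\begin{bmatrix}\z&-v_n\\-\bar v_n\z&1\end{bmatrix},
\qquad
A_n=\begin{bmatrix}x-v_n&-1\\1&0\end{bmatrix}.
\end{equation}

\begin{definition}
The sequence $v$ is \emph{transparent} on $E$ if the products $A_n\cdots A_l$, $n\ge l$, are bounded uniformly in $n$, $l$ and the spectral parameter in $E$.
\end{definition}

By subordinacy theory (\cite{G,S96}; \cite[Sect.~10.9]{S} and \cite{GDO} in case (C)), a transparent operator is \emph{purely a.c.\ on $E$}: its maximal spectral measure, restricted to $E$, is equivalent to Lebesgue measure on $E$. The same holds for its half-line restrictions.

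Put $E^*=E$ in case (C) and $E^*=E\cup(-E)$ in case (S). Let $K\subset\bbT$ be the set of $\xi$ whose spectral parameter lies in $E^*$. In case (S), $K=-K$ and $0,\pi\notin K$.

Fix exponents $0<\beta<\beta_1<\beta_2<1$ and a function $\chi$ on $\bbT$, even in case (S), such that
\begin{equation}\label{chi}
0\le\chi\le1,\qquad \{\chi=1\}=K,\qquad |\hat\chi(p)|\le Ce^{-|p|^{\beta_2}}.
\end{equation}
The last condition defines a non-quasianalytic class. So one can take for $1-\chi$ a rapidly convergent positive combination of bumps covering $\bbT\setminus K$. Define the linear filter
\begin{equation}\label{P}
(Pu)_n=\sum_pP_pu_{n+p},\qquad P_p=\widehat{(1-\chi)}(p).
\end{equation}
Since $1-\chi$ is continuous, nonnegative and not identically zero,
\begin{equation}\label{q}
q:=\sup_{p\ne0}|P_p|<P_0.
\end{equation}

\subsection{Correlated disorder: a brief discussion}
For a weak stationary potential, the Lyapunov exponent at $2\cos(\xi/2)$ is, to second order, proportional to the power spectrum of the potential at $\xi$. Izrailev and Krokhin \cite{IK} therefore proposed to produce mobility edges by filtering noise, as in \eqref{P}. In general such edges are only approximate, because higher orders make the exponent positive again \cite{GK}. Our task is to correct the filter so that the cancellation becomes exact. The correction has to be small at every site, for an input that does not decay and has no recurrence properties.

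\subsection{Main results}
Sequences $u$ are complex in case (C) and real in case (S), and $\|u\|$ is the supremum norm.

\begin{theorem}[Correction Theorem]\label{main}
There are $\e_0>0$ and a map $\cV$ from the ball $\|u\|\le\e_0$ into $l^\infty(\bbZ)$, commuting with the shift and with $\cV(0)=0$, such that:
\begin{itemize}
\item[(i)] $\cV(u)$ is transparent on $E$, with a bound independent of $u$;
\item[(ii)] if $\|u\|,\|u'\|\le\e\le\e_0$, then
\begin{equation}\label{lip}
\bigl|\cV(u)_n-\cV(u')_n-(P(u-u'))_n\bigr|\le\delta(\e)\sum_le^{-|n-l|^\beta}|u_l-u'_l|,
\end{equation}
where $\delta(\e)\to0$ as $\e\to0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{univ}
Let $T$ be an aperiodic invertible measure preserving transformation of a standard probability space $\Omega$. There is a measurable $f$ of arbitrarily small supremum norm such that the operator with coefficients $v_n=f(T^n\omega)$ is purely a.c.\ on $E$ for every $\omega$, and the map $\omega\mapsto v$ is injective outside a null set. In particular the process $v$ is isomorphic to $(\Omega,T)$.
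\end{theorem}

\begin{theorem}\label{edge}
Let $u_n$ be independent and uniform on $[-\e,\e]$, with $\e>0$ small, and let $v=\cV(u)$. Then:
\begin{itemize}
\item[1.] The process $v$ is isomorphic to a nontrivial Bernoulli shift, so it is mixing of all orders and has positive entropy. Also $|\operatorname{Cov}(v_0,v_n)|\le Ce^{-c|n|^\beta}$.
\item[2.] Almost surely the spectrum contains the unit circle in case (C), and $[-2,2]$ in case (S).
\item[3.] On $E$ the spectrum is purely a.c.\ and $\gamma=0$.
\item[4.] Outside $E^*$ we have $\gamma>0$ Lebesgue a.e., and almost surely the spectrum is purely singular. For almost every boundary condition the half-line operator has pure point spectrum there, with exponentially decaying eigenfunctions.
\end{itemize}
\end{theorem}

Thus every closed proper subset of the circle of positive measure is exactly the essential support of the a.c.\ spectrum of a Bernoulli CMV matrix. For Schr\"odinger operators, the endpoints of any compact interval in $(0,2)$ can be made true mobility edges.

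\begin{theorem}\label{top}
Let $T$ be a homeomorphism of a compact metric space $(\Omega,d)$ and let $g$ be continuous (real in case (S)). For small $\e$ the function
\begin{equation}\label{feps}
f_\e(\omega)=\cV\bigl((\e g(T^n\omega))_{n\in\bbZ}\bigr)_0
\end{equation}
is continuous, $f_\e=\e\sum_pP_p\,g\circ T^p+o(\e)$ uniformly, and the operator with coefficients $f_\e(T^n\omega)$ is purely a.c.\ on $E$ for every $\omega$. If $T$ has a nonperiodic orbit, $g$ can be chosen Lipschitz (smooth, on a manifold) so that $f_\e$ is nonconstant. Moreover:
\begin{itemize}
\item[(a)] If $T^{\pm1}$ and $g$ are Lipschitz, then, for $d=d(\omega,\omega')<1$,
\[
|f_\e(\omega)-f_\e(\omega')|\le C\exp\bigl(-c(\log1/d)^\beta\bigr).
\]
\item[(b)] If $\Omega$ is a compact manifold, $g\in C^\infty$, and the derivatives of $T^n$ of each order grow at most polynomially in $|n|$, then $f_\e\in C^\infty$.
\end{itemize}
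\end{theorem}

Part (a) applies to the full shift and to the cat map, for any $\beta<1$. The value $\beta=1$ is H\"older continuity, so Theorems \ref{adz} and \ref{top} are both sharp on this scale. Part (b) applies to the skew-shift $(s,t)\mapsto(s+\vartheta,t+s)$. With $g=\cos2\pi t$ one has $\int f_\e g=\e P_0/2+o(\e)$, so $f_\e$ really depends on the skew variable.

\begin{remark}
1. There is no conflict with Theorem \ref{kotani}. A real-valued process can be both Bernoulli and deterministic, as is a Gaussian process whose spectral density vanishes on an interval.

2. In case (C) the set $E$ cannot be the whole circle, by Rakhmanov's theorem. If $E$ is an arc, Bernstein--Szeg\H o approximation shows that our half-line measures have density bounded above and below inside $E$. So the Szeg\H o condition of \cite{PVY} holds for this density, and what fails is the hypothesis on the spectrum outside $E$.

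3. We do not claim that the \emph{whole} spectrum is a.c., as it is in \cite{VY}. In Theorem \ref{edge} we do not determine the spectral type on $-E$ in case (S), and we do not prove point spectrum on the whole line.
\end{remark}

The proof uses Newton's method with modifying terms and analytic approximation, which go back to Moser \cite{M} and Zehnder \cite{Ze}. Conjugation to nonconstant rotations appears in \cite{AFK}, and monotonicity in a complexified parameter is exploited in \cite{K,AK}. The step particular to this paper is Proposition \ref{linear}. It solves the linearized problem for all spectral parameters at once, with one modifying term per site and no assumption on the dynamics.

\section{From the spectral problem to an equation on the circle}

In case (S) fix a real odd function $\sigma$ on $\bbT$ with $|\hat\sigma(p)|\le Ce^{-|p|^{\beta_2}}$ and
\[
\sigma(\xi)=\frac1{2\sin(\xi/2)},\qquad\xi\in K\cap(0,\pi).
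\]
In case (C) put $\sigma=0$. For $\xi\in\bbT$ and small $y,\alpha$ define
\begin{align*}
\text{(C)}\quad&F(y,\alpha)=\frac{\z y-\alpha}{1-\bar\alpha\z y},&&\rho(y)=1-|y|^2,\\
\text{(S)}\quad&F(y,\alpha)=\frac{\z y}{1-i\sigma(\z-1)y}-\alpha,&&\rho(y)=1-2\sigma\Im y,
\end{align*}
with $\alpha$ real in case (S). In both cases
\begin{gather}
F=\z y-\alpha+O(|y|^2+|\alpha|^2),\qquad\rho=1+O(|y|),\label{F1}\\
|F_y(y,\alpha)|\,\rho(y)=\rho(F(y,\alpha)),\label{F2}\\
F(y,\alpha)-F(y',\alpha)=\bigl(F_y(y,\alpha)F_y(y',\alpha)\bigr)^{1/2}(y-y'),\label{F3}
\end{gather}
where the root is the one close to $\z$. Identity \eqref{F3} holds for every M\"obius map. In case (C), \eqref{F2} is the Schwarz--Pick equality. In case (S) put $\kappa=-i\sigma(\z-1)$. Then
\[
2\Re(\kappa y)=2\sigma\Im((\z-1)y),\qquad|\kappa|^2=2\sigma\Im(\z\bar\kappa),
\]
and so
\[
|1+\kappa y|^2\rho(F)=|1+\kappa y|^2-2\sigma\Im\bigl(\z y(1+\bar\kappa\bar y)\bigr)=\rho(y).
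\]
This is \eqref{F2}. Note that it holds for any real value of $\sigma$.

Given $u$, we look for functions $y_n$ on $\bbT$ and \emph{numbers} $W_n$, real in case (S), such that
\begin{equation}\label{eq}
y_{n+1}=F(y_n,\,W_n+\chi u_n)\quad\text{on }\bbT,\qquad n\in\bbZ.
\end{equation}
Outside $K$ this equation has no spectral meaning. Its role there is to make the problem uniquely solvable.

\begin{lemma}\label{transp}
If \eqref{eq} holds and $\sup_n\|y_n\|_\infty$, $\|W\|$, $\|u\|$ are small enough, then $v=u+W$ is transparent on $E$, with a bound depending only on $E$.
\end{lemma}

\begin{proof}
On $K$ we have $W_n+\chi u_n=v_n$. In case (C), equation \eqref{eq} then says that the M\"obius action of $A_n$ takes $y_n$ to $y_{n+1}$.

In case (S), let $\xi\in K\cap(0,\pi)$, $z=e^{-i\xi/2}$ and $m_n=z+y_n$. Here $\kappa=1/z$, and \eqref{eq} becomes $m_{n+1}=x-v_n-1/m_n$. This is again the action of $A_n$.

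Hence each product $A_n\cdots A_l$ maps some point of a fixed compact subset of the disk, respectively of the lower half-plane, into the same subset. The matrices of $U(1,1)$, respectively $SL(2,\bbR)$, with this property form a bounded set.
\end{proof}

For a sequence $f=(f_n)$ of $2\pi$-periodic functions holomorphic in $|\Im\xi|<h\le1$, put
\[
\|f\|_{h,r}=\sup_n\,\max_{k\le r}\,\sup_{|\Im\xi|<h}|f_n^{(k)}(\xi)|.
\]
For $h=0$ this denotes the supremum of the $C^r(\bbT)$ norms. For fixed $r$ these norms are submultiplicative up to a constant independent of $h$. Put $f^\#(\xi)=\overline{f(\bar\xi)}$. We extend $F$ and $\rho$ to the strip by writing $y^\#,\alpha^\#$ for $\bar y,\bar\alpha$. They become rational functions of their arguments.

A function is \emph{symmetric} if its Fourier coefficients are real. The functions $\z$, $i\sigma$, and in case (S) also $\chi$, are symmetric. Symmetry is preserved by $\#$ and by rational operations with real coefficients. In case (S) the functions $y_n$ will be symmetric.

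\section{The linear problem}

Given nonvanishing functions $\lambda_n$, put $\Lambda_{n,n}=1$ and
\[
\Lambda_{n,l}=\lambda_n\cdots\lambda_{l+1}\quad(l<n),\qquad
\Lambda_{n,l}=(\lambda_{n+1}\cdots\lambda_l)^{-1}\quad(l>n).
\]
Then $\Lambda_{n,l}=\lambda_n\Lambda_{n-1,l}$ and $\Lambda_{n,l-1}=\Lambda_{n,l}\lambda_l$ for all $n,l$. In this section all constants are absolute, and $\delta_0>0$ is a small one.

\begin{lemma}\label{osc}
Let $0\le h\le1$, $|\lambda_n|=1$ on $\bbR$, and $\|\lambda-\z\|_{h,5}\le\delta_0$. Then
\begin{gather}
\Bigl|\int\Lambda_{n,l}\,\varphi\,dm\Bigr|\le\frac{C\|\varphi\|_{C^2}}{(1+|n-l|)^2},\label{osc1}\\
|\Lambda_{n,l}(\xi)|\le e^{-|n-l||\Im\xi|/2}\quad\text{if }(n-l)\Im\xi\ge0,\ |\Im\xi|\le h.\label{osc2}
\end{gather}
\end{lemma}

\begin{proof}
Write $\lambda_n=e^{i(\xi+\theta_n)}$, where $\theta_n$ is periodic, real on $\bbR$, and $\|\theta\|_{h,5}\le1/2$. Then $|\Im\theta_n(\xi)|\le|\Im\xi|/2$, which gives \eqref{osc2}. On $\bbR$ the phase of $\Lambda_{n,l}$ has first derivative at least $|n-l|/2$ in modulus. Its second and third derivatives are at most $|n-l|/2$. Two integrations by parts give \eqref{osc1}.
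\end{proof}

\begin{proposition}\label{linear}
Let $0<h\le1$, $|\lambda_n|=1$ on $\bbR$, and
\[
\|\lambda-\z\|_{h,5}+\|c-1\|_{h,5}+\|c'\|_{h,5}\le\delta_0.
\]
For every $g$ with $\|g\|_{h,2}<\infty$ there are functions $\eta_n$ and numbers $w_n$ such that
\begin{equation}\label{lin}
\eta_{n+1}-\lambda_n\eta_n+c_nw_n+c'_n\bar w_n=g_n,
\end{equation}
\begin{equation}\label{linest}
\|w\|\le C\|g\|_{h,2},\qquad\|\eta\|_{h',5}\le\frac{C\|g\|_{h,2}}{h(h-h')^6}\quad(h'<h).
\end{equation}
The construction commutes with the shift. If $\lambda,c,c',g$ are symmetric, then $\eta$ is symmetric and $w$ is real.
\end{proposition}

\begin{proof}
Let $\|f\|_{h,2}<\infty$, and put
\[
d_n^+=\sum_{l<n}\Lambda_{n-1,l}f_l\quad(\Im\xi=h),\qquad
d_n^-=-\sum_{l\ge n}\Lambda_{n-1,l}f_l\quad(\Im\xi=-h).
\]
By \eqref{osc2} the series converge and $|d_n^\pm|\le Ch^{-1}\|f\|_{h,2}$. Both satisfy $d^\pm_{n+1}=\lambda_nd_n^\pm+f_n$.

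We join the negative frequencies of $d^+$ to the nonnegative frequencies of $d^-$. Let $\int_\pm$ denote the mean over a period of the line $\Im s=\pm h$, and let $k(s,\xi)=(e^{i(\xi-s)}-1)^{-1}$. Expanding $k$ in geometric series gives Cauchy's formula $f_n(\xi)=\int_+f_nk-\int_-f_nk$ for $|\Im\xi|<h$. Define
\begin{equation}\label{etaw}
\eta_n(\xi)=\int_+d_n^+k-\int_-d_n^-k,\qquad
w_n=\int_+d_n^+e^{is}-\int_-d_n^-e^{is}.
\end{equation}
Then $\|\eta\|_{h',5}\le Ch^{-1}(h-h')^{-6}\|f\|_{h,2}$, and
\[
\eta_{n+1}-\lambda_n\eta_n=f_n+\int_+d_n^+Q_n-\int_-d_n^-Q_n,
\]
where $Q_n(s,\xi)=(\lambda_n(s)-\lambda_n(\xi))k(s,\xi)$.

The kernel $Q_n$ has no pole at $s=\xi$. For $\lambda_n=\z$ it equals $-e^{is}$. So, with $\varphi_n=\lambda_n-\z$, we have $Q_n=-e^{is}+R_n$, where
\[
R_n(s,\xi)=(s-\xi)k(s,\xi)\int_0^1\varphi_n'(\xi+t(s-\xi))\,dt.
\]
By periodicity we may assume $|\Re(s-\xi)|\le\pi$. This gives $|\partial_s^a\partial_\xi^bR_n|\le C\delta_0$ for $a,b\le2$. The term $-e^{is}$ contributes $-w_n$. Therefore the left side of \eqref{lin} equals $f_n+(\cE f)_n$, where
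\begin{equation}\label{E}
(\cE f)_n=(c_n-1)w_n+c'_n\bar w_n+\int_+d_n^+R_n-\int_-d_n^-R_n.
\end{equation}

Now insert the series for $d_n^\pm$ and move the contour of each term to the real line:
\[
w_n=\sum_{l\in\bbZ}\int\Lambda_{n-1,l}f_l\,e^{is}\,dm(s),\qquad
\int_+d_n^+R_n-\int_-d_n^-R_n=\sum_{l\in\bbZ}\int\Lambda_{n-1,l}f_l\,R_n\,dm(s).
\]
By \eqref{osc1},
\[
\|w\|\le C\|f\|_{h,2},\qquad\|\cE f\|_{h,2}\le C\delta_0\|f\|_{h,2}.
\]
The point is that these constants do not depend on $h$. For small $\delta_0$ the real-linear operator $\cE$ has norm at most $1/2$. Taking $f=(I+\cE)^{-1}g$ gives \eqref{lin} and \eqref{linest}.

Every step commutes with the shift. Symmetry is preserved, because $s\mapsto-\bar s$ maps each contour to itself and $k(-\bar s,-\bar\xi)=\overline{k(s,\xi)}$.
\end{proof}

\section{Proof of the Correction Theorem: existence}\label{secN}

From now on constants may depend on $\chi$, $\sigma$ and the exponents. Put
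\[
t_j=(3/2)^j,\qquad h_j=t_j^{1-1/\beta_1},\qquad M_j=(4t_{j+1})^{1/\beta_2},\qquad j\ge0.
\]
Note that $h_0=1$ and that $h_j-h_{j+1}$ is a fixed multiple of $h_j$.

Let $\chi_j,\sigma_j$ be the Fourier sums of $\chi,\sigma$ over $|p|\le M_j$. They are real on $\bbR$ and keep the parity of $\chi,\sigma$. Since $\beta_2>\beta_1$, we have $h_{j+1}M_{j+1}^{1-\beta_2}\to0$. So for large $j$ and $|p|\le M_{j+1}$ we have $h_{j+1}|p|\le|p|^{\beta_2}/2$. Consequently, for all $j$,
\begin{equation}\label{appr}
\|\chi_{j+1}-\chi_j\|_{h_{j+1},5}+\|\sigma_{j+1}-\sigma_j\|_{h_{j+1},5}
\le C\sum_{|p|>M_j}|p|^5e^{-|p|^{\beta_2}/2}\le Ce^{-t_{j+1}}.
\end{equation}
In particular $\|\chi_j\|_{h_j,5}$ and $\|\sigma_j\|_{h_j,5}$ are bounded.

We construct $y^{(j)},W^{(j)}$, starting from $y^{(0)}=0$, $W^{(0)}=0$. At step $j$ the functions $F$ and $\rho$ are formed with $\sigma_j$ in place of $\sigma$. Dropping the index $j$ from $y$ and $W$, put
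\[
\alpha_n=W_n+\chi_ju_n,\qquad e_n=F(y_n,\alpha_n)-y_{n+1},\qquad r_j=\|e\|_{h_j,2}.
\]
Put also $\rho_n=\rho(y_n)$, $\tilde\rho_n=\rho(F(y_n,\alpha_n))$, and
\begin{equation}\label{coef}
\lambda_n=\frac{F_y\,\rho_n}{\tilde\rho_n},\qquad c_n=-\frac{F_\alpha}{\tilde\rho_n},\qquad
c'_n=-\frac{F_{\alpha^\#}}{\tilde\rho_n},\qquad g_n=\frac{e_n}{\tilde\rho_n}.
\end{equation}
The derivatives are taken at $(y_n,\alpha_n)$.

By \eqref{F2}, $|\lambda_n|=1$ on $\bbR$, although $y$ is only an approximate solution. By \eqref{F1}, Proposition \ref{linear} applies with $h=h_j$ as long as $\|y\|_{h_j,5}+\|W\|+\|u\|$ stays below a fixed constant. With the resulting $\eta,w$ set
\[
y^{(j+1)}_n=y_n+\rho_n\eta_n,\qquad W^{(j+1)}_n=W_n+w_n.
\]
In case (S), $y^{(j+1)}$ is again symmetric and $W^{(j+1)}$ is real. By \eqref{linest},
\begin{equation}\label{incr}
\|y^{(j+1)}-y^{(j)}\|_{h_{j+1},5}+\|W^{(j+1)}-W^{(j)}\|\le Ch_j^{-7}r_j.
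\end{equation}

We estimate the new error, keeping $\chi_j,\sigma_j$ for the moment. By Taylor's formula it equals
\[
\tilde\rho_n\bigl(g_n+\lambda_n\eta_n-c_nw_n-c_n'\bar w_n-\eta_{n+1}\bigr)
+(\tilde\rho_n-\rho_{n+1})\eta_{n+1}+\text{terms quadratic in }(\eta_n,w_n).
\]
The first bracket vanishes by \eqref{lin}. Since $F(y_n,\alpha_n)=y_{n+1}+e_n$, the sequence $\tilde\rho_n-\rho_{n+1}$ has norm $O(r_j)$ in $\|\cdot\|_{h_j,2}$. Now replace $\chi_j,\sigma_j$ by $\chi_{j+1},\sigma_{j+1}$. Since $\partial_\sigma F=O(y^2)$, \eqref{appr} yields
\begin{equation}\label{rec}
r_{j+1}\le Ch_j^{-14}r_j^2+C\bigl(\|u\|+\|y^{(j+1)}\|_{h_{j+1},5}^2\bigr)e^{-t_{j+1}}.
\end{equation}

We claim that $r_j\le B\|u\|e^{-t_j}$ for all $j$, if $B$ is a large constant and $\|u\|\le\e_0$ is small. For $j=0$ this holds because $e=-\chi_0u$. Suppose it holds up to $j$. Summing \eqref{incr} gives
\[
\|y^{(j+1)}\|_{h_{j+1},5}+\|W^{(j+1)}\|\le CB\|u\|.
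\]
Now $2t_j=t_{j+1}+t_j/2$, and $h_j^{-14}e^{-t_j/2}$ is bounded. So \eqref{rec} gives
\[
r_{j+1}\le C\bigl(\|u\|+B^2\|u\|^2\bigr)e^{-t_{j+1}},
\]
with $C$ independent of $B$. Choose first $B\ge2C$, and then $\e_0$ so small that $B^2\e_0\le1$ and $CB\e_0$ is below the threshold mentioned after \eqref{coef}. The claim follows.

By \eqref{incr} the iterates converge to some $y,W$, and
\begin{equation}\label{conv}
\|y^{(j)}\|_{h_j,5}\le C\|u\|,\qquad
\|y-y^{(j)}\|_{0,5}+\|W-W^{(j)}\|\le C\|u\|e^{-t_j/2}.
\end{equation}
The limit solves \eqref{eq}. Define
\[
\cV(u)=u+W.
\]
This map commutes with the shift and vanishes at $0$. Lemma \ref{transp} gives part (i) of Theorem \ref{main}.

\section{Proof of the Correction Theorem: dependence on the data}

Let $(y,W)$ and $(y',W')$ be the solutions just constructed for $u$ and $u'$, with $\|u\|,\|u'\|\le\e$. Put $\alpha_n=W_n+\chi u_n$ and $\alpha'_n=W_n'+\chi u_n'$. The difference of the two solutions satisfies an exact linear equation of the type \eqref{lin}.

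To see this, let $\mu=(F_y(y,\alpha)F_y(y',\alpha'))^{1/2}$. The expression $F(y,\alpha)-F(y',\alpha')-\mu(y-y')$ is holomorphic near zero in $y,y',\alpha,\bar\alpha,\alpha',\bar\alpha'$, regarded as independent variables. By \eqref{F3} it vanishes when $(\alpha,\bar\alpha)=(\alpha',\bar\alpha')$. Hence it equals
\[
-b\,(\alpha-\alpha')-b'\,(\bar\alpha-\bar\alpha')
\]
with holomorphic $b,b'$. By \eqref{F1}, $b=1$ and $b'=0$ at the origin.

Put $\Delta_n=(y_n-y_n')(\rho(y_n)\rho(y'_n))^{-1/2}$. Then
\begin{equation}\label{diff}
\Delta_{n+1}=\lambda_n\Delta_n-s_n,\qquad
s_n=c_n(\alpha_n-\alpha_n')+c_n'\overline{(\alpha_n-\alpha_n')}.
\end{equation}
Here $\lambda_n$ is the geometric mean of the multipliers \eqref{coef} of the two solutions, so it is unimodular on $\bbR$. The functions $c_n,c_n'$ are $b,b'$ divided by $(\rho(F(y_n,\alpha_n))\rho(F(y'_n,\alpha'_n)))^{1/2}$. Thus $\lambda-\z$, $c-1$ and $c'$ are $O(\e)$ in $\|\cdot\|_{0,5}$.

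By \eqref{diff}, $\Lambda_{n,l}s_l=\Lambda_{n,l-1}\Delta_l-\Lambda_{n,l}\Delta_{l+1}$. Integrate over $\bbT$ and sum over $l$. The boundary terms tend to zero by \eqref{osc1}, so
\begin{equation}\label{orth}
\sum_l\int\Lambda_{n,l}\,s_l\,dm=0,\qquad n\in\bbZ.
\end{equation}

\begin{lemma}\label{decay}
Let $\varphi_l$ be any of $c_l,\ \chi c_l,\ c_l',\ \chi c_l'$. Then
\[
\Bigl|\int\Lambda_{n,l}\varphi_l\,dm\Bigr|\le C(1+N)e^{-N^{\beta_1}/3},\qquad N=|n-l|.
\]
\end{lemma}

\begin{proof}
Let $N\ge1$. In the formulas for $\lambda$ and $\varphi$ substitute the $j$-th approximations of $y,y',W,W',\chi,\sigma$. This gives $\lambda^{(j)},\varphi^{(j)}$, holomorphic and bounded in $|\Im\xi|<h_j$. By \eqref{F2} and \eqref{conv}, $\lambda^{(j)}$ satisfies the hypotheses of Lemma \ref{osc} with $h=h_j$.

On $\bbR$ these functions differ from $\lambda,\varphi$ by at most $Ce^{-t_j/2}$. All the multipliers are unimodular there, so the substitution changes the integral by at most $C(1+N)e^{-t_j/2}$. Moving the contour to $\Im\xi=\pm h_j$ and using \eqref{osc2}, we bound the new integral by $Ce^{-Nh_j/2}$.

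Take the largest $j$ with $t_j\le N^{\beta_1}$. Then $Nh_j\ge t_j\ge\frac23N^{\beta_1}$, and the lemma follows.
\end{proof}

At $\e=0$ the four integrals of Lemma \ref{decay} equal $\delta_{nl}$, $\hat\chi(l-n)$, $0$, $0$. In general they differ from these values by at most $C\e(1+N)$, since $|\Lambda_{n,l}-\z^{n-l}|\le C\e N$ on $\bbR$. So they differ by at most $D_{n-l}$, where
\[
D_p=C(1+|p|)\min\bigl(\e,\,e^{-|p|^{\beta_1}/3}\bigr).
\]
The norm $\|D\|_\beta=\sum_p|D_p|e^{|p|^\beta}$ is submultiplicative under convolution. By dominated convergence, $\|D\|_\beta\to0$ as $\e\to0$.

Put $a=u-u'$ and
\[
X_n=\Bigl|W_n-W_n'+\sum_l\hat\chi(l-n)a_l\Bigr|.
\]
This is the left side of \eqref{lip}. Since $\alpha_l-\alpha_l'=W_l-W_l'+\chi a_l$, relation \eqref{orth} gives
\[
X\le2D*\bigl(|W-W'|+|a|\bigr)\le2D*X+2D*G*|a|,\qquad G_p=\delta_{p0}+|\hat\chi(-p)|.
\]
The sequence $X$ is bounded. After decreasing $\e_0$ we have $\|2D\|_\beta\le1/2$, and iteration gives
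\[
X\le\sum_{k\ge1}(2D)^{*k}*G*|a|.
\]
The kernel on the right has $\|\cdot\|_\beta$ norm at most $C\|D\|_\beta$. This proves \eqref{lip} and completes the proof of Theorem \ref{main}. \qed

\medskip
In particular, $\cV$ is continuous in the topology of pointwise convergence.

\section{From the Correction Theorem to the dynamics}

\begin{lemma}\label{inj}
There is $L$ such that, for small $\e$, the map $\cV$ is injective on the set of sequences with $\|u\|\le\e$ whose nonzero entries are at mutual distance at least $L$.
\end{lemma}

\begin{proof}
Using \eqref{q}, choose $L$ with $\sum_{|p|\ge L/2}|P_p|\le(P_0-q)/2$. Let $a=u-u'$ be the difference of two such sequences. If $a_n\ne0$, then $a$ has at most one other nonzero entry at distance less than $L/2$ from $n$. Therefore
\[
|(Pa)_n|\ge P_0|a_n|-q\|a\|-\tfrac12(P_0-q)\|a\|.
\]
Taking the supremum over these $n$ gives $\|Pa\|\ge\frac12(P_0-q)\|a\|$. By \eqref{lip},
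\[
\|\cV(u)-\cV(u')\|\ge\bigl(\tfrac12(P_0-q)-C\delta(\e)\bigr)\|a\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
Since $T$ is aperiodic, there is a measurable set $B$ such that $B,TB,\dots,T^LB$ are disjoint and $\Omega'=\bigcup_nT^nB$ has full measure. This is the standard marker set from the proof of Rokhlin's lemma. Take a Borel injection $\phi:\Omega\to[1/2,1]$ and put
\[
u_n(\omega)=\e\,(\phi1_B)(T^n\omega),\qquad f(\omega)=\cV(u(\omega))_0.
\]
Then $f(T^n\omega)=\cV(u(\omega))_n$, and this sequence is transparent on $E$. Also $|f|\le C\e$.

By Lemma \ref{inj}, the sequence $\cV(u(\omega))$ determines $u(\omega)$. For $\omega\in\Omega'$ some entry $u_n(\omega)$ is nonzero. It determines $T^n\omega$, and hence $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{top}]
Continuity, the expansion of $f_\e$ and the spectral statement follow from Theorem \ref{main}.

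If $\omega_0$ is not periodic, choose $g$ with $|g|\le1$, $g(\omega_0)=1$, and $g(T^n\omega_0)=0$ for $0<|n|\le N$. As $N\to\infty$, the values of $\sum_pP_p\,g\circ T^p$ at $\omega_0$ and $T\omega_0$ tend to $P_0$ and $P_{-1}$. These differ by \eqref{q}. So $f_\e$ is nonconstant for large $N$ and small $\e$.

(a) If $\ell>1$ is a Lipschitz constant for $T^{\pm1}$, then \eqref{lip} gives
\[
|f_\e(\omega)-f_\e(\omega')|\le C\sum_ne^{-|n|^\beta}\min(1,\ell^{|n|}d).
\]
Splitting the sum at $|n|=\log(1/d)/(2\log\ell)$ gives the claim.

(b) We first bound the derivatives of one Newton step,
\[
(u,y^{(j)},W^{(j)})\mapsto(y^{(j+1)},W^{(j+1)}),
\]
regarded as a map between real Banach spaces with the norms of Section \ref{secN}.

The data \eqref{coef} are rational functions of $(u,y,W)$ and their $\#$-conjugates, so they have bounded derivatives of each order. Consider the products $\Lambda_{n,l}$ in the series for $d^\pm$, on the lines $\Im s=\pm h_j$. By \eqref{osc2}, a $k$-th derivative of such a product is at most $C_k(1+|n-l|)^ke^{-|n-l|h_j/2}$. Summing over $l$, we see that the operators $f\mapsto d^\pm$ are smooth, with $k$-th derivatives at most $C_kh_j^{-k-1}$.

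By \eqref{etaw} and \eqref{E}, the operators $f\mapsto(\eta,w)$ and $\cE$ then have $k$-th derivatives at most $C_kh_j^{-C_k}$. So does $(I+\cE)^{-1}$, whose norm is at most $2$, and hence so does the whole step. Since $\log(1/h_j)=O(j)$, the chain rule and induction on $k$ show that the $k$-th derivative of $u\mapsto W^{(j)}$ is at most $\exp(C_k(1+j)^2)$.

Let $u^j(\omega)$ be the sequence $\e g(T^n\omega)$, replaced by zero for $|n|>t_j^{1/\beta}$. Put
\[
f^j(\omega)=\e g(\omega)+W^{(j)}(u^j(\omega))_0.
\]
By the hypothesis on $T$, the map $u^j:\Omega\to l^\infty$ has $C^k$ norm at most $e^{C_k(1+j)}$. Hence $\|f^j\|_{C^k}\le\exp(C_k(1+j)^2)$. By \eqref{conv} and \eqref{lip}, $\|f_\e-f^j\|_\infty\le Ce^{-t_j/2}$.

Recall that $t_j=(3/2)^j$. The interpolation inequality $\|\varphi\|_{C^k}^2\le C_k\|\varphi\|_\infty\|\varphi\|_{C^{2k}}$ now gives $\sum_j\|f^{j+1}-f^j\|_{C^k}<\infty$ for every $k$.
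\end{proof}

\section{Mobility edges}

\begin{proof}[Proof of Theorem \ref{edge}]
By continuity of $\cV$, the topological support of the process $v$ is $\cV([-\e,\e]^{\bbZ})$. It contains $0$ and the sequences $v^t=\cV(t\mathbf e)$, $0<t\le\e$, where $\mathbf e_n=\delta_{n0}$. By \eqref{lip},
\begin{equation}\label{vt}
\|v^t-tP\mathbf e\|_{l^1}=o(t)\quad(t\to0),\qquad
\sum_n(P\mathbf e)_n\z^{-n}=1-\chi(\xi).
\end{equation}

1. By \eqref{vt} the support has more than one point. So $v$ is a nontrivial factor of a Bernoulli shift, and it is Bernoulli by Ornstein's theorem \cite{O}. Replacing $u_l$ by $0$ for $|l-n|\ge N$ changes $v_n$ by at most $Ce^{-N^\beta/2}$. With $N=|n|/2$ the variables obtained in this way from $v_0$ and $v_n$ are independent. This gives the covariance bound.

2. Almost surely some sequence of shifts of $v$ converges pointwise to $0$. The corresponding operators converge strongly, so the spectrum contains the free spectrum.

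3. This follows from transparency.

4. We use Kotani's support argument, as in \cite{KKS}. By Theorem \ref{kotani}, the sequences $0$ and $v^t$ are reflectionless on $Z$. The first of these shows that $Z$ lies in the free spectrum, up to a null set.

Fix $\xi\in(0,2\pi)$ and consider a summable coefficient sequence $v$. Write the matrices \eqref{tm} in the basis of free solutions and factor out the free evolution. The $n$-th factor is then $I+O(|v_n|)$, with an off-diagonal entry $C(\xi)v_n\z^{-n}+O(|v_n|^2)$, where $C(\xi)\ne0$. The product over $\bbZ$ converges, and its corresponding entry is
\[
b(\xi;v)=C(\xi)\sum_nv_n\z^{-n}+O(\|v\|_{l^1}^2),\qquad\|v\|_{l^1}\to0.
\]
This entry vanishes exactly when the reflection coefficient does. By \eqref{vt},
\[
b(\xi;v^t)=tC(\xi)(1-\chi(\xi))+o(t).
\]
Let $t\to0$ along a sequence. At almost every point of $Z$ the left side vanishes for all these $t$. Hence $\chi(\xi)=1$, that is, $\xi\in K$ by \eqref{chi}. So $Z\subset E^*$ up to a null set. By Theorem \ref{kotani} there is no a.c.\ spectrum outside $E^*$.

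The last assertion follows in the usual way. By the Oseledets--Ruelle theorem and Fubini's theorem, almost surely the following holds for Lebesgue a.e.\ spectral parameter outside $E^*$: one solution decays exponentially at $+\infty$, and all solutions independent of it grow exponentially. By spectral averaging (\cite{SW}, \cite[Sect.~10.2]{S}), the exceptional null set has zero spectral measure for a.e.\ boundary condition. At spectrally almost every point, the solution satisfying the boundary condition is polynomially bounded. It must therefore be the decaying one.
\end{proof}

\end{document}
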